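\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{lm}[thry]{Lemma}
\newtheorem{co}[thry]{Corollary}
\newtheorem{dt}[thry]{Definition}
\newtheorem{re}[thry]{Remark}

\def\C{\mathbb C}\def\P{\mathbb P}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cQ{\mathcal Q}\def\cS{\mathcal S}\def\cV{\mathcal V}\def\cW{\mathcal W}
\def\NS{\mathrm{NS}}\def\Pic{\mathrm{Pic}}\def\Ext{\mathrm{Ext}}
\def\Hom{\mathrm{Hom}}\def\SU{\mathrm{SU}}\def\PU{\mathrm{PU}}\def\ch{\mathrm{ch}}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The existence problem in arbitrary rank]{Vector bundles on non-Kählerian surfaces. The existence problem in arbitrary rank}
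\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact complex surface with odd first Betti number. We determine which topological vector bundles on $X$, of any rank, admit a holomorphic structure. The answer is a sharp lower bound for the discriminant.

We prove that the same bound decides the existence of Hermite-Einstein connections for every Gauduchon metric and, when the discriminant is not zero, the existence of stable structures. The stable bundles are found in the flip passages issuing from split bundles. In particular, every Hermitian non-Kählerian surface carries irreducible $\SU(r)$-instantons of every positive charge, for every $r\geq2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Holomorphic structures on topological bundles}

Let $X$ be a compact, connected complex surface. A differentiable complex vector bundle $E$ of rank $r\geq 2$ on $X$ is determined up to isomorphism by $r$, $c_1(E)$ and $c_2(E)$. Put
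$$\Delta(E):=2r\,c_2(E)-(r-1)c_1(E)^2=c_1(E)^2-2r\,\ch_2(E)\ .$$
This integer does not change when $E$ is tensored by a line bundle.

If $E$ has a holomorphic structure, then $c_1(E)$ belongs to the Néron-Severi group $\NS(X)$. On a projective surface this condition is also sufficient \cite{Sch}. On a non-algebraic surface it is not. Bănică and Le Potier \cite{BL} proved that one must also have $\Delta(E)\geq 0$. They determined the bundles which admit a \emph{filtrable} holomorphic structure, i.e. one having coherent subsheaves of all ranks. But non-filtrable bundles exist \cite{EF}, and the general existence problem remained open. We refer to \cite{Br} for its history, and to \cite{KY}, \cite{TT} for tori and K3 surfaces.

We call $X$ \emph{non-Kählerian} if $b_1(X)$ is odd. For these surfaces the problem has been solved in \emph{rank two} in the following cases:
\begin{itemize}
\item primary Kodaira surfaces, by Aprodu, Brînzănescu and Toma \cite{ABT},
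\item class VII surfaces, by Teleman and Toma \cite{TT},
\item elliptic surfaces, by Brînzănescu and Moraru \cite{BM1}.
\end{itemize}
In higher rank there are spectral descriptions of bundles on Hopf surfaces \cite{Mo} and on principal elliptic bundles \cite{BHT}. To our knowledge no general numerical criterion is available.

\subsection{Gauduchon stability and instantons. The problem}

A Gauduchon metric $g$ on $X$ defines a degree $\deg_g$ and a slope $\mu=\deg_g/\rk$ for torsion-free sheaves, hence notions of stability and polystability \cite{LT}. By the Kobayashi-Hitchin correspondence \cite{Bu}, \cite{LT}, polystable structures correspond to Hermite-Einstein connections, and stable structures to irreducible ones.

It is usually much harder to decide whether $E$ has a stable structure than whether it has a holomorphic one. Already on $\P^2$ the answer is intricate \cite{DL}. The general existence theorem of Taubes \cite{Ta} requires the charge to be large in terms of $b_+(X)$, and a flat 4-torus has no $\SU(2)$-instanton of charge one \cite{BvB}. Stable bundles of rank two on non-Kählerian elliptic surfaces are studied in \cite{BH}, \cite{Te1}, \cite{BM2}.

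\medskip\noindent{\bf Problem:} {\it Let $(X,g)$ be a non-Kählerian Gauduchon surface and $r\geq2$. For which pairs $(c_1,c_2)$ does there exist a holomorphic bundle of rank $r$ on $X$? For which pairs can it be chosen polystable, or stable?}

\subsection{Flip passages and the existence theorem}\label{intro3}

Our starting point is Teleman's description \cite{Te2} of a rank two instanton moduli space around a circle of regular reductions, on a surface with $b_1=1$. The degree is not constant on $\Pic^0(X)$. When the summands of a split bundle move, the difference $f$ of their degrees therefore changes sign along a circle. Near this circle the moduli space is a \emph{flip passage}: a family of $\C^*$-quotients of the sum $H'\oplus H''$ of the two extension spaces, taken at the varying level $f$. The fibre contains $\P(H')$ where $f<0$, and $\P(H'')$ where $f>0$.

We use this mechanism to produce bundles. On a non-Kählerian surface \emph{every} direct sum of two stable bundles can be moved to such a wall, whatever the ranks, the Chern classes and the metric. We show that the projective spaces on the two sides still consist of stable bundles, with no regularity assumption. They can both be empty only if the discriminant of the sum vanishes. So it is enough to find the smallest discriminant of a holomorphic bundle.

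To state the result we need some notation (see the Appendix). There are classes $e_1,\dots,e_b\in\NS(X)$ with
\begin{equation}\label{ei}
e_i\cdot e_j=-\delta_{ij}\ ,\qquad c_1(\cK_X)=e_1+\dots+e_b\ \hbox{ modulo torsion},
\end{equation}
chosen as follows.
\begin{itemize}
\item If $b_1(X)=1$, they form a basis of $H^2(X,\Z)$ modulo torsion.
\item If $b_1(X)\geq3$, they are the total transforms of the exceptional curves over the minimal model $X_0$.
\end{itemize}
For $c\in\NS(X)$ let $k_i\in\{0,\dots,r-1\}$ be the residue of $-c\cdot e_i$ modulo $r$.

When $b_1(X)\geq 3$, the surface has an elliptic fibration $\pi:X\to B$ over a curve of genus $\gamma=(b_1(X)-1)/2$. Its smooth fibres are torsors under a fixed elliptic curve $A$. Put $\hat A:=\Pic^0(A)$. Restricting a line bundle of class $c$ to the fibres gives a holomorphic map $\varphi:B\to\hat A$, well defined up to translation. Let $\Gamma_\varphi\subset B\times\hat A$ be its graph, and put
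$$\cW_\varphi:=(p_B)_*\,\cO_{B\times \hat A}\big(\Gamma_\varphi+(r-1)(B\times\{0\})\big)\ .$$
This is a bundle of rank $r$ on the curve $B$. We denote by
$$s_r(c):=\deg\cW_\varphi-r\max\{\deg\cN\,|\ \cN\subset\cW_\varphi\hbox{ a line subbundle}\}$$
its first Segre invariant. One has $0\leq s_r(c)\leq(r-1)\gamma$. When $b_1(X)=1$ we put $s_r(c):=0$. In both cases we define
$$m(r,c):=2s_r(c)+\sum_{i=1}^b k_i(r-k_i)\ .$$

\begin{thry}\label{main}
Let $(X,g)$ be a non-Kählerian Gauduchon surface, and let $E$ be a differentiable bundle of rank $r\geq 2$ on $X$ with $c_1(E)\in\NS(X)$. The following conditions are equivalent:
\begin{enumerate}[1.]
\item $E$ admits a holomorphic structure.
\item $\Delta(E)\geq m(r,c_1(E))$.
\item $E$ admits a $g$-polystable holomorphic structure.
\end{enumerate}
If $\Delta(E)\neq0$, they are also equivalent to:
\begin{enumerate}[1.]\setcounter{enumi}{3}
\item $E$ admits a $g$-stable holomorphic structure.
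\end{enumerate}
In 3 and 4 the isomorphism class of the determinant can be prescribed arbitrarily in $\Pic^{c_1(E)}(X)$.
\end{thry}

The surface need not be minimal, multiple fibres are allowed, and the classification of class VII surfaces is not used. Note that condition 2 does not involve the metric.

\begin{co}\label{cor}
Let $X$ be a non-Kählerian surface and $r\geq 2$.
\begin{enumerate}[1.]
\item If $b_1(X)=1$, a bundle of rank $r$ which admits a holomorphic structure also admits a filtrable one.
\item If $X$ is minimal and $b_1(X)=3$ (for instance a primary Kodaira surface), a bundle $E$ of rank $r$ admits a holomorphic structure if and only if $c_1(E)\in\NS(X)$ and $\Delta(E)\geq0$.
\item For every Hermitian metric on $X$ and every $k\geq1$ there is an irreducible anti-self-dual $\SU(r)$-connection with $c_2=k$.
\end{enumerate}
\end{co}

For $r=2$, statements 1 and 2 recover results of \cite{TT} and \cite{ABT}. In statement 3 the number $b_+(X)$ can be arbitrarily large.

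Two matters lie outside the theorem. First, we do not treat Kählerian non-algebraic surfaces. Second, when $\Delta(E)=0$ a Hermite-Einstein connection is projectively flat, so condition 4 becomes a question about irreducible representations of $\pi_1(X)$ in $\PU(r)$. The exception is necessary, since a primary Hopf surface has no such representation.

Besides the idea taken from \cite{Te2}, the proof uses several known techniques. Non-split extensions near a wall are a standard source of stable bundles when the polarization varies (see \cite{Q}), and we combine them with Serre's construction. Spectral curves, direct images from covers and modifications along fibres are used in \cite{BH}, \cite{Te1}, \cite{ABT}, \cite{BM1}, \cite{BHT}. For $r=2$, the invariant $s_r(c)$ is, up to sign, the invariant of the ruled surface which appears in \cite{BM1}.

\section{Flip passages associated with pairs of bundles}

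Throughout this section $(X,g)$ is a non-Kählerian Gauduchon surface, and ``bundle'' means holomorphic vector bundle. We fix a holomorphic family of topologically trivial line bundles $(\cL_\zeta)_{\zeta\in\C^*}$ with
$$\deg_g(\cL_\zeta)=C\ln|\zeta|\ ,\qquad C>0$$
(see section \ref{facts}), and we put $\cV_\zeta:=\cV\otimes\cL_\zeta$.

\subsection{Generic twists}

\begin{lm}\label{gv}
Let $\cV$ be a bundle on $X$. For $\zeta$ outside a discrete subset of $\C^*$ one has $H^0(\cV_\zeta)=H^2(\cV_\zeta)=0$. In particular $\chi(\cV)\leq0$.
\end{lm}
\begin{proof}
Fix a Hermitian metric on $\cV$ and give $\cL_\zeta$ a Hermite-Einstein metric. The Einstein constant is a fixed positive multiple of $\deg_g(\cL_\zeta)$. So for small $|\zeta|$ the mean curvature of $\cV_\zeta$ is negative definite, and $H^0(\cV_\zeta)=0$ by the maximum principle. By Serre duality, the same argument gives $H^2(\cV_\zeta)=0$ for large $|\zeta|$.

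By Grauert's semicontinuity theorem, the sets where $h^0>0$ and where $h^2>0$ are analytic in $\C^*$. They are proper subsets, hence discrete. Finally $\chi(\cV)=\chi(\cV_\zeta)$.
\end{proof}

Since $\chi(\cO_X)=0$, the Riemann-Roch theorem gives $\Delta(\cV)=-\chi(\cV^\vee\otimes\cV)$. Thus $\Delta(\cV)\geq0$, which is the inequality of \cite{BL}. For a direct sum we get
\begin{equation}\label{sum}
\Delta\Big(\bigoplus_j\cG_j\Big)=\sum_{i,j}-\chi(\cG_i^\vee\otimes\cG_j)\ ,
\end{equation}
and all terms on the right are non-negative.

\begin{lm}\label{nonempty}
If $\Delta(\cF\oplus\cG)>0$, then $\chi(\cG^\vee\otimes\cF)<0$ or $\chi(\cF^\vee\otimes\cG)<0$.
\end{lm}
\begin{proof}
Let $\rho$, $\sigma$ be the ranks of $\cF$, $\cG$, and put $\xi:=c_1(\cF)/\rho-c_1(\cG)/\sigma$. By Riemann-Roch,
$$-\chi(\cG^\vee\otimes\cF)-\chi(\cF^\vee\otimes\cG)=\frac{\sigma}{\rho}\Delta(\cF)+\frac{\rho}{\sigma}\Delta(\cG)-\rho\sigma\,\xi^2\ .$$
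The three terms on the right are non-negative, because $\xi^2\leq0$. If both Euler characteristics vanish, then $\Delta(\cF)=\Delta(\cG)=0$, and (\ref{sum}) gives $\Delta(\cF\oplus\cG)=0$.
\end{proof}

\subsection{The stable extensions next to the wall}

It is convenient to keep track of the margin in the stability inequality.

\begin{dt}
A bundle $\cF$ is uniformly stable if there is $a>0$ (a margin for $\cF$) such that
$$\deg_g(\cS)-\mu(\cF)\rk\cS\leq-a$$
for every coherent subsheaf $\cS$ with $0<\rk\cS<\rk\cF$. A torsion-free sheaf is irreducible if it has no coherent subsheaf of intermediate rank.
\end{dt}

Irreducible bundles, and in particular line bundles, are uniformly stable. Twisting by a line bundle does not change the margins.

Given uniformly stable bundles $\cF$, $\cG$, define the harmonic function
$$f:\C^*\to\R\ ,\qquad f(\zeta):=\mu(\cF_\zeta)-\mu(\cG)\ .$$
It vanishes on a circle, which parameterizes polystable bundles $\cF_\zeta\oplus\cG$. By Lemma \ref{gv}, away from a discrete set the spaces
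$$H'_\zeta:=\Ext^1(\cG,\cF_\zeta)\ ,\qquad H''_\zeta:=\Ext^1(\cF_\zeta,\cG)$$
have dimensions $-\chi(\cG^\vee\otimes\cF)$ and $-\chi(\cF^\vee\otimes\cG)$. These are the data of a flip passage. The next proposition shows that $\P(H'_\zeta)$ consists of stable bundles just on the side $f<0$ of the circle. It also allows the quotient to be singular at finitely many points.

\begin{pr}\label{flip}
Let $\cF$, $\cG$ be uniformly stable bundles and $n\geq0$. Let $x_1,\dots,x_n\in X$ be distinct points, and let $\cG_0$ be the kernel of an epimorphism $\cG\to\cQ:=\bigoplus_i\C_{x_i}$.
\begin{enumerate}[1.]
\item There is $\varepsilon>0$ such that, whenever $-\varepsilon<f(\zeta)<0$, every locally free non-split extension
\begin{equation}\label{ext}
0\to\cF_\zeta\to\cE\to\cG_0\to0
\end{equation}
is uniformly stable.
\item Suppose that $n>0$ or $\chi(\cG^\vee\otimes\cF)<0$. Then a locally free non-split extension (\ref{ext}) exists for all $\zeta$ outside a discrete set.
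\end{enumerate}
\end{pr}
\begin{proof}
1. Put $\rho:=\rk\cF$ and $R:=\rk\cE$. By Lelong's inequality, the volumes of the curves in $X$ have a positive lower bound. Choose a common margin $a$ for $\cF$ and $\cG$ which is smaller than $\deg_g\cO(D)$ for every non-zero effective divisor $D$. Put $\varepsilon:=a/2\rho$, and write $f$ for $f(\zeta)\in(-\varepsilon,0)$.

The function $\delta(\cS):=\deg_g(\cS)-\mu(\cG)\rk\cS$ is additive in exact sequences, and $\delta(\cE)=\rho f$. Let $\cS\subset\cE$ with $0<\rk\cS<R$. We have to bound
$$\theta(\cS):=\deg_g(\cS)-\mu(\cE)\rk\cS=\delta(\cS)+\frac{\rk\cS}{R}\,\rho|f|$$
by a negative constant. Put $\cS':=\cS\cap\cF_\zeta$, and let $\cS''\subset\cG$ be the image of $\cS$. Then:
\begin{itemize}
\item $\delta(\cS')\leq f\rk\cS'\leq0$, and $\delta(\cS')\leq-a$ if $0<\rk\cS'<\rho$.
\item $\delta(\cS'')\leq0$, and $\delta(\cS'')\leq-a$ unless $\cS''$ is zero or has finite colength in $\cG$.
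\end{itemize}
For the second point, note that if $\cS''$ has full rank but not finite colength, then $\det\cS''=\det(\cG)(-D)$ with $D$ effective and non-zero.

If $\delta(\cS')\leq-a$ or $\delta(\cS'')\leq-a$, then $\theta(\cS)\leq-a/2$. Since $0<\rk\cS<R$, only two cases remain.

In the first case $\rk\cS'=\rho$ and $\cS''=0$. Then $\theta(\cS)\leq-\rho|f|(1-\rho/R)$, a negative constant.

In the second case $\cS'=0$ and $\cS''$ has finite colength in $\cG$. The inverse of $\cS\to\cS''$ is a morphism $\cG\to\cE$ defined outside a finite set. It extends to $X$ by Hartogs' theorem, because $\cG$ and $\cE$ are locally free. Its composition with $\cE\to\cG_0\subset\cG$ is the identity. Hence $\cG_0=\cG$ and (\ref{ext}) splits, so this case does not occur.

\medskip\noindent
2. If $n=0$, the hypothesis gives $H^1(\cG^\vee\otimes\cF_\zeta)\neq0$ for all $\zeta$, and any non-zero class will do.

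Suppose $n>0$. By Lemma \ref{gv} we may assume $H^2(\cG^\vee\otimes\cF_\zeta)=0$. In the exact sequence
$$\Ext^1(\cG_0,\cF_\zeta)\to\Ext^2(\cQ,\cF_\zeta)\to\Ext^2(\cG,\cF_\zeta)=0$$
the middle term is $\bigoplus_i\mathcal{E}xt^1(\cG_0,\cF_\zeta)_{x_i}$, and the first map is localization. So there is an extension whose germ is non-zero at every $x_i$.

At $x_i$ the sheaf $\cG_0$ is the sum of the maximal ideal $\mathfrak m$ and a free module, and $\Ext^1(\mathfrak m,\cO^{\rho})\simeq\C^\rho$. In a suitable basis of $\cF_\zeta$, a non-zero class gives the sum of the Koszul sequence $0\to\cO\to\cO^2\to\mathfrak m\to0$ and a split sequence of free modules. Therefore $\cE$ is locally free.
\end{proof}

The bundle $\cE$ obtained in this way has the rank and the first Chern class of $\cF\oplus\cG$, and $\chi(\cE)=\chi(\cF\oplus\cG)-n$. Exchanging $\cF$ and $\cG$ gives the other side of the flip. We now iterate the construction.

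\begin{pr}\label{iterate}
Let $\cV=\cG_1\oplus\dots\oplus\cG_l$ be a sum of $l\geq2$ uniformly stable bundles, and let $n\geq0$. Suppose that $n>0$ or $\Delta(\cV)>0$. Then there is a stable bundle $\cE$ with
$$\rk\cE=\rk\cV\ ,\qquad c_1(\cE)=c_1(\cV)\ ,\qquad\chi(\cE)=\chi(\cV)-n\ .$$
If the $\cG_j$ are line bundles, $\cE$ can be chosen filtrable.
\end{pr}
\begin{proof}
We first combine two summands. If $n>0$, apply Proposition \ref{flip} to $\cG_1$, $\cG_2$ and $n$ points. If $n=0$, formula (\ref{sum}) allows us to renumber the summands so that $\Delta(\cG_1\oplus\cG_2)>0$. By Lemma \ref{nonempty}, Proposition \ref{flip} then applies to this pair in one of the two orders. In both cases we obtain a uniformly stable bundle $\cE_2$ with $\Delta(\cE_2)>0$.

Suppose that $\cE_{j-1}$ is uniformly stable with $\Delta(\cE_{j-1})>0$. Then $\Delta(\cE_{j-1}\oplus\cG_j)>0$ by (\ref{sum}). Lemma \ref{nonempty} and Proposition \ref{flip}, now with no points, give a uniformly stable bundle $\cE_j$ with the rank and the Chern classes of $\cE_{j-1}\oplus\cG_j$. Put $\cE:=\cE_l$. It has a filtration whose quotients are twists of the $\cG_j$ outside a finite set, which proves the last claim.
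\end{proof}

\section{The existence theorem}

\subsection{The spectral divisor of a bundle}

In this subsection $b_1(X)\geq3$. We write $X_y:=\pi^{-1}(y)$ for $y\in B$, and $\varphi_{\cL}:B\to\hat A$ for the map associated with a line bundle $\cL$ (Lemma \ref{lines}). We use the fact that every curve in $X$ lies in a fibre, and that the fibres define torsion classes.

\begin{dt}
A spectral divisor of type $(r,\varphi)$ is an effective divisor $Z$ on $B\times\hat A$, with no component of the form $\{y\}\times\hat A$, which cuts on each $\{y\}\times\hat A$ a divisor $Z_y$ of degree $r$ and sum $\varphi(y)$. We put
$$d(Z):=Z\cdot(B\times\{0\})\ ,$$
and we denote by $d_r(\varphi)$ the minimum of $d(Z)$ over all such divisors.
\end{dt}

By Lemma \ref{segre}, if $\varphi$ is associated with the class $c$, then
\begin{equation}\label{sd}
s_r(c)=r\,d_r(\varphi)-\deg\varphi\ .
\end{equation}

\begin{pr}\label{spectral}
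Let $\cV$ be a bundle of rank $r\geq1$ on $X$. There is a spectral divisor $Z$ of type $(r,\varphi_{\det\cV})$ with the following properties.
\begin{enumerate}[1.]
\item For all but finitely many $y\in B$, the bundle $\cV|_{X_y}$ is semistable of degree $0$, and its Jordan-Hölder factors are the points of $Z_y$.
\item $d(Z)\leq-\chi(\cV)$. In particular $\chi(\cV)\leq-d_r(\varphi_{\det\cV})$.
\item If $X$ is minimal and $r=1$, then $\chi(\cV)=-\deg\varphi_\cV$.
\end{enumerate}
\end{pr}
\begin{proof}
Let $\lambda(\zeta)\in\hat A$ be the restriction of $\cL_\zeta$ to a smooth fibre. By Lemma \ref{lines}, $\lambda:\C^*\to\hat A$ is a covering homomorphism.

\medskip\noindent{\it Step 1. The set of $\lambda(\zeta)$ for which $\pi_*(\cV\otimes\cL_\zeta^\vee)\neq0$ has at most $r$ elements.}

Otherwise we find non-zero morphisms $\cM_i\to\cV$, $1\leq i\leq r+1$, where $\cM_i=\cL_{\zeta_i}\otimes\pi^*\cN_i$ and the $\lambda(\zeta_i)$ are distinct. Let $\rho\leq r$ be maximal such that $\cM_1\oplus\dots\oplus\cM_\rho\to\cV$ is injective, and let $\cS$ be the saturation of the image. Then $\cM_{\rho+1}$ maps to $\cS$.

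The torsion sheaf $\cS/\bigoplus_{i\leq\rho}\cM_i$ is supported on finitely many fibres. On a general fibre we therefore get a non-zero morphism $\cM_{\rho+1}\to\bigoplus_{i\leq\rho}\cM_i$. This is impossible, because these line bundles have degree $0$ on the fibre and are pairwise non-isomorphic there.

\medskip\noindent{\it Step 2. A divisor on $B\times\C^*$.}

The map $X\times\C^*\to B\times\C^*$ is proper and flat, with one-dimensional fibres. So the derived direct image of the family $\cV\otimes\cL_\zeta^\vee$ is locally represented, compatibly with base change, by a morphism of vector bundles $K^0\to K^1$ \cite[Chapter III]{BS}. The two ranks are equal, since the Euler characteristic on a fibre is $0$. By Step 1 the determinant of this morphism is not identically zero. It defines an effective divisor $D$ on $B\times\C^*$.

For general $\zeta$ the sheaf $\pi_*(\cV\otimes\cL_\zeta^\vee)$ vanishes. Then $R^1\pi_*(\cV\otimes\cL_\zeta^\vee)$ is the cokernel of $K^0\to K^1$ on $B\times\{\zeta\}$, and its length is the degree of $D$ on this curve. The Leray spectral sequence gives
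\begin{equation}\label{length}
\deg(D|_{B\times\{\zeta\}})=-\chi(\cV\otimes\cL_\zeta^\vee)=-\chi(\cV)\ .
\end{equation}

\medskip\noindent{\it Step 3. Descent to $B\times\hat A$.}

Let $D^h$ be obtained from $D$ by removing the components of the form $\{y\}\times\C^*$. There are finitely many of them, by (\ref{length}). For $\zeta\in\ker\lambda$, the line bundle $\cL_\zeta$ is trivial in a neighborhood of each smooth fibre. Hence $D^h$ is invariant under $\ker\lambda$, and it descends to an effective divisor $Z$ on $B\times\hat A$. Formula (\ref{length}) gives $d(Z)\leq-\chi(\cV)$.

Let $X_y$ be a smooth fibre with $\{y\}\times\C^*\not\subset D$. A general degree $0$ twist of $\cV|_{X_y}$ has no sections, so $\cV|_{X_y}$ has no subbundle of positive degree. It is thus semistable of degree $0$. By \cite{At} it is a direct sum of iterated self-extensions of line bundles of degree $0$.

The determinant divisor is additive in exact sequences, and for a line bundle of degree $0$ it is the corresponding reduced point of $\hat A$. Therefore $Z_y$ is the sum of the Jordan-Hölder factors. This proves 1, and it shows that $Z$ has type $(r,\varphi_{\det\cV})$. Claim 2 follows.

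Finally suppose that $X$ is minimal and $r=1$. Each fibre is a multiple of a smooth elliptic curve, and the restriction of $\cV$ to it is filtered by line bundles of degree $0$ on that curve. By Lemma \ref{lines}, a general twist of this restriction has no sections. Hence $D=D^h$. Since $Z$ is the graph of $\varphi_\cV$, formula (\ref{length}) proves 3.
\end{proof}

\subsection{Bundles with minimal discriminant}

Now let $X$ be any non-Kählerian surface. We call $c\in\NS(X)$ \emph{normalized} if $-c\cdot e_i=k_i$ for all $i$. Tensoring a bundle of rank $r$ by a line bundle of class $\sum a_ie_i$ makes its first Chern class normalized. It changes neither $\Delta$ nor $m$.

Write a normalized class as $c=c^0+\sum k_ie_i$, and define an integer $d=d(r,c)$ as follows.
\begin{itemize}
\item If $b_1(X)=1$, the class $c^0$ is torsion. Put $d:=0$.
\item If $b_1(X)\geq3$, the class $c^0$ comes from a line bundle $\cL^0$ on $X_0$. Put $\varphi:=\varphi_{\cL^0}$ and $d:=d_r(\varphi)$.
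\end{itemize}
In the second case Proposition \ref{spectral} gives $(c^0)^2=2\chi(\cL^0)=-2\deg\varphi$. So by (\ref{sd}) we have, in both cases,
$$2s_r(c)=2rd+(c^0)^2\ .$$

Let $E$ be a differentiable bundle of rank $r$ with $c_1(E)=c$. By (\ref{ei}), the integer given by the Riemann-Roch formula is $\chi(E)=\ch_2(E)+\frac12\sum k_i$. Since $c^2=(c^0)^2-\sum k_i^2$, we obtain
\begin{equation}\label{key}
\Delta(E)-m(r,c)=-2r\big(\chi(E)+d\big)\ .
\end{equation}

\begin{pr}\label{minimal}
Let $r\geq2$ and let $c\in\NS(X)$ be normalized.
\begin{enumerate}[1.]
\item Every holomorphic bundle $\cV$ of rank $r$ with $c_1(\cV)=c$ satisfies $\chi(\cV)\leq-d$.
\item Equality holds for some direct sum of irreducible bundles. If $b_1(X)=1$, it holds for a direct sum of line bundles.
\end{enumerate}
\end{pr}
\begin{proof}
1. This is Lemma \ref{gv} if $b_1(X)=1$, and Proposition \ref{spectral} otherwise.

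\medskip\noindent
2. Suppose first that $b_1(X)=1$. For $1\leq j\leq r$ choose a line bundle of class $\sum_{i:\,k_i\geq j}e_i$, and twist one of them by a line bundle of class $c^0$. By (\ref{ei}) each has Euler characteristic $0$. Their sum has first Chern class $c$.

Suppose now that $b_1(X)\geq3$. We proceed in four steps.

\medskip\noindent{\it Step 1. Direct images.}
Let $Z$ be a spectral divisor of type $(r,\varphi)$ with $d(Z)=d$. Let $C$ be the normalization of a component of $Z$, with its projections $p:C\to B$ and $u:C\to\hat A$. Let $Y$ be the normalization of $X_0\times_BC$, and $q:Y\to X_0$ the natural map.

Near a fibre, $X_0$ has the form $(\mathbb D\times A)/\Z_m$, where $\mathbb D$ is a disc (section \ref{facts}). The normalized base change of $\mathbb D$ is a union of discs. Hence $Y$ has the local form $(\mathbb D'\times A)/\Z_{m'}$, where $\Z_{m'}\subset\Z_m$ is the stabilizer of one of these discs. So $Y$ is smooth, and it is a quasi-bundle over $C$ with fibre $A$. Its fibres define torsion classes, as do those of $X_0$. Therefore $Y$ is a minimal non-Kählerian surface, with $b_1(Y)\geq3$.

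By Lemma \ref{lines} there is a line bundle $\cM$ on $Y$ with $\varphi_\cM=u$. The map $q$ is finite and flat, so $q_*\cM$ is a bundle of rank $\deg p$. Its restriction to a general fibre over $y$ is the sum of the line bundles $u(z)$, $z\in p^{-1}(y)$. Proposition \ref{spectral}, applied to $Y$, gives
$$\chi(q_*\cM)=\chi(\cM)=-\deg u\ .$$
Take the direct sum over the components of $Z$, counted with their multiplicities. We obtain a bundle $\cV_0$ of rank $r$ on $X_0$ with $\varphi_{\det\cV_0}=\varphi$ and $\chi(\cV_0)=-d$.

\medskip\noindent{\it Step 2. The torsion part of the first Chern class.}
By Lemma \ref{lines}, $c_1(\cV_0)-c^0$ is a sum of classes of reduced fibres. Let $F$ be one of these fibres. It is a smooth elliptic curve on which $\cV_0$ has degree $0$. By (\ref{MS}), applied to the dual bundle, $\cV_0|_F$ has a quotient line bundle $\cN$ with $\deg\cN\leq0$.

The kernel of $\cV_0\to\cN$ is locally free. It has first Chern class $c_1(\cV_0)-[F]$ and Euler characteristic $\chi(\cV_0)-\deg\cN$. Repeating this operation, we obtain a bundle $\cV_1$ on $X_0$ with $c_1(\cV_1)=c^0$ and $\chi(\cV_1)\geq-d$.

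\medskip\noindent{\it Step 3. Blowups.}
Let $\beta:X''\to X'$ be the blowup of a point, with exceptional curve $e$. Let $\cV'$ be a bundle of rank $r$ on $X'$, and $0\leq k<r$. The restriction of $\beta^*\cV'(e)$ to $e$ is $\cO_e(-1)^r$. Let $\cV''$ be the kernel of an epimorphism $\beta^*\cV'(e)\to\cO_e(-1)^{r-k}$. It is locally free, and $\cV''/\beta^*\cV'\simeq\cO_e(-1)^k$. Hence
$$c_1(\cV'')=\beta^*c_1(\cV')+ke\ ,\qquad\chi(\cV'')=\chi(\cV')\ .$$
Applying this to the successive blowups $X\to X_0$, we obtain a bundle $\cV_2$ on $X$ with $c_1(\cV_2)=c$ and $\chi(\cV_2)\geq-d$.

\medskip\noindent{\it Step 4. Splitting.}
Choose a filtration of $\cV_2$ by saturated subsheaves, of maximal length. Its quotients are torsion-free and irreducible. Their biduals $\cG_j$ are irreducible bundles. The sum $\cV:=\bigoplus\cG_j$ has $c_1(\cV)=c$ and $\chi(\cV)\geq\chi(\cV_2)\geq-d$. By claim 1, $\chi(\cV)=-d$.
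\end{proof}

\subsection{The construction of the stable bundles}

Proposition \ref{iterate} needs at least two summands. The next lemma treats the case of a single one.

\begin{lm}\label{single}
Suppose that $b_1(X)\geq3$. Let $\cV$ be an irreducible bundle of rank $r\geq2$, and let $n\geq0$. There is an irreducible bundle $\cE$ of rank $r$ with $c_1(\cE)=c_1(\cV)$ and $\chi(\cE)=\chi(\cV)-n$.
\end{lm}
\begin{proof}
Let $Z$ be the spectral divisor of $\cV$. Suppose that $Z_y$ is supported at one point for general $y$. Then $Z$ is $r$ times the graph of a holomorphic map $u:B\to\hat A$. Choose a line bundle $\cM$ with $\varphi_\cM=u$. Then $\pi_*(\cV\otimes\cM^\vee)\neq0$, so $\cV$ has a subsheaf of rank one, a contradiction.

Hence, on a general fibre $F$, the bundle $\cV|_F$ surjects onto a sum $\cN_1\oplus\cN_2$ of two non-isomorphic line bundles of degree $0$. Let $\cN$ be a line bundle of degree $1$ on $F$. Non-zero morphisms $\cN_1\to\cN$ and $\cN_2\to\cN$ vanish at different points. So $\cV|_F$ has a quotient line bundle of degree $1$, as well as one of degree $0$.

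Choose $N\geq n$ with $N[F]=0$ in $H^2(X,\Z)$, and $N$ distinct general fibres. Take a quotient of degree $1$ on $n$ of them, and one of degree $0$ on the others. The kernel $\cE$ of the resulting epimorphism from $\cV$ is locally free and has the required invariants. It is irreducible, because it is a subsheaf of full rank of $\cV$.
\end{proof}

\begin{proof} (of Theorem \ref{main})
We may assume that $c:=c_1(E)$ is normalized. Clearly 3 and 4 imply 1. By Proposition \ref{minimal} and formula (\ref{key}), 1 implies 2.

Assume 2. By (\ref{key}), $\chi(E)=-d-n$ for an integer $n\geq0$. Let $\cV=\cG_1\oplus\dots\oplus\cG_l$ be the sum of irreducible bundles given by Proposition \ref{minimal}. It is enough to construct a bundle with rank $r$, first Chern class $c$ and Euler characteristic $-d-n$, since these data determine the underlying differentiable bundle.

If $\Delta(E)=0$, then $n=0$, because $\Delta(E)=m(r,c)+2rn$ and $m(r,c)\geq0$. Twist the $\cG_j$ by line bundles $\cL_{\zeta_j}$ so that their slopes agree. Their sum is a polystable structure on $E$.

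If $\Delta(E)\neq0$, then $n>0$ or $\Delta(\cV)>0$. When $l\geq2$, Proposition \ref{iterate} gives a stable structure on $E$. When $l=1$ we have $b_1(X)\geq3$, and Lemma \ref{single} gives an irreducible, hence stable, structure. Thus 2 implies 3, and it implies 4 when $\Delta(E)\neq0$.

Finally, $\Pic^0(X)$ is a divisible group. So a twist by one of its elements gives the determinant any prescribed isomorphism class.
\end{proof}

\begin{proof} (of Corollary \ref{cor})
1. When $b_1(X)=1$ the $\cG_j$ in the proof above are line bundles, so the bundles constructed there are filtrable.

2. Here $b=0$ and $\gamma=1$, so $0\leq m(r,c)\leq2(r-1)$. By (\ref{key}), $\Delta(E)\equiv m(r,c)$ modulo $2r$. Therefore $\Delta(E)\geq0$ is equivalent to $\Delta(E)\geq m(r,c)$.

3. Anti-self-duality is conformally invariant, so we may assume that the metric is Gauduchon. One has $m(r,0)=0$, and $\Delta=2rk>0$. The theorem gives a stable bundle with trivial determinant and $c_2=k$. Its Hermite-Einstein connection is the required instanton.
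\end{proof}

\begin{re}
For $\gamma\geq2$ the inequality $\Delta\geq0$ is not sufficient in general. Let $X$ be minimal, and let $c$ be a class with $0<\deg\varphi\leq r$. A spectral divisor with $d(Z)=1$ would have a component birational to $\hat A$ and dominating $B$, which is impossible. Since $d_r(\varphi)\geq\deg\varphi/r>0$, we get $d_r(\varphi)\geq2$. The bundle with $c_1=c$ and $\chi=-1$ thus has $\Delta=2(r-\deg\varphi)\geq0$, but no holomorphic structure.
\end{re}

\section{Appendix}

\subsection{Non-Kählerian surfaces}\label{facts}

We use the following standard facts \cite[Chapters IV--VI]{BHPV}, \cite[Chapter 3]{Br}. A compact complex surface admits a Kähler metric if and only if $b_1$ is even. If $b_1(X)$ is odd, then $\chi(\cO_X)=0$, and the intersection form is negative definite on $\NS(X)$ modulo torsion.

Suppose that $b_1(X)=1$. Then $p_g=0$, $\NS(X)=H^2(X,\Z)$ and $c_1(\cK_X)^2=-b_2(X)$. By Donaldson's theorem \cite{Do}, the intersection form has a basis with $e_i\cdot e_j=-\delta_{ij}$. The class $c_1(\cK_X)$ is characteristic, so its coordinates are odd. Their squares add up to $b_2(X)$, so they are $\pm1$. Changing signs gives (\ref{ei}).

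Suppose that $b_1(X)\geq3$. The minimal model $X_0$ is a \emph{quasi-bundle} over a curve $B$ of genus $(b_1(X)-1)/2$. This means that an elliptic curve $A$ acts on $X_0$, and that near each fibre the map $X_0\to B$ is equivariantly isomorphic to
$$(\mathbb D\times A)/\Z_m\to\mathbb D/\Z_m\ .$$
Here $\Z_m$ acts faithfully on the disc $\mathbb D$ by rotations and on $A$ by translations, and $m=1$ for all but finitely many fibres. A fibre has square zero, so its class is torsion. Hence every curve lies in a fibre. By the canonical bundle formula $c_1(\cK_{X_0})$ is torsion too, which gives (\ref{ei}).

For $b_1(X)$ odd and any Gauduchon metric, $\deg_g$ is not identically zero on $\Pic^0(X)$ \cite[Section 1.3]{LT}. The map $H^1(X,\C)\to H^1(X,\cO_X)$ is surjective, so every element of $\Pic^0(X)$ is flat. Unitary flat bundles have degree $0$. It follows that there is $\eta\in H^1(X,\Z)$ for which the flat bundles $\cL_\zeta$ with holonomy $\zeta^{\eta}$ satisfy $\deg_g(\cL_\zeta)=C\ln|\zeta|$ with $C>0$.

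\subsection{Line bundles on quasi-bundles}

A line bundle on $X$ is the pull-back of a line bundle on $X_0$, twisted by exceptional divisors. So it is enough to define $\varphi_\cL$ on $X_0$.

\begin{lm}\label{lines}
Let $\pi:Y\to C$ be a non-Kählerian quasi-bundle with fibre $A$.
\begin{enumerate}[1.]
\item For a line bundle $\cL$ on $Y$, restriction to the smooth fibres defines a holomorphic map $\varphi_\cL:C\to\hat A$. Up to translation it depends only on $c_1(\cL)$.
\item Every holomorphic map $u:C\to\hat A$ has the form $\varphi_\cL$.
\item If $\varphi_\cL=0$, then $c_1(\cL)$ is a sum of classes of reduced fibres.
\item For every reduced fibre $F$, the homomorphism $\C^*\to\Pic^0(F)$ given by $\zeta\mapsto\cL_\zeta|_F$ is a covering.
\end{enumerate}
\end{lm}
\begin{proof}
1. The degree of $\cL$ on a fibre is $0$, and translations act trivially on $\hat A$. So the map is well defined and holomorphic away from the multiple fibres. Near a multiple fibre, the pull-back of $\cL$ to $\mathbb D\times A$ gives a $\Z_m$-invariant holomorphic map $\mathbb D\to\hat A$. It descends to the required extension.

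One has $\varphi_{\cL\otimes\cL'}=\varphi_\cL+\varphi_{\cL'}$. For $\cL\in\Pic^0(Y)$ the map $\varphi_\cL$ is null-homotopic, hence constant.

2. Write $A=\C/\Lambda$ and $(\mathbb D\times A)/\Z_m=(\mathbb D\times\C)/\Lambda'$, where $\Lambda'/\Lambda=\Z_m$. The natural map $\Hom(\Lambda',\C^*)\to\hat A$ is a surjective morphism of complex Lie groups. So $u$ lifts locally to a holomorphic family of characters $\psi_w$, with $w=z^m$ the coordinate on $C$. The factor of automorphy $\psi_{z^m}$ defines a line bundle near the fibre, which induces $u$.

Near a smooth fibre such a line bundle is unique up to isomorphism. These germs therefore form a section of $R^1\pi_*\cO_Y^*$. It comes from $\Pic(Y)$, because $\pi_*\cO_Y^*=\cO_C^*$ and $H^2(C,\cO_C^*)=0$.

3. The sheaf $\pi_*\cL$ is a line bundle on $C$, so it has a non-zero meromorphic section. Hence $\cL$ is associated with a divisor, which is a combination of reduced fibres. Their classes are torsion, so the coefficients can be made non-negative.

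4. Suppose that $\eta$ vanishes on a smooth fibre. Then a multiple of $\eta$ comes from $H^1(C,\Z)$. But $\deg_g$ vanishes on the image of the compact group $\Pic^0(C)$, which contradicts the choice of $\eta$. By the local model, $\eta$ is therefore non-zero on every reduced fibre $F$. Unitary characters inject into $\Pic^0(F)$, so our homomorphism is not constant. It is thus a covering.
\end{proof}

\subsection{Spectral divisors and Segre invariants}

By a theorem of Mukai and Sakai \cite{MS}, a bundle $\cW$ of rank $r$ on a smooth compact curve of genus $\gamma$ has a line subbundle $\cN$ with
\begin{equation}\label{MS}
\deg\cW-r\deg\cN\leq(r-1)\gamma\ .
\end{equation}

\begin{lm}\label{segre}
Let $\varphi:B\to\hat A$ be holomorphic. The first Segre invariant of $\cW_\varphi$ equals $r\,d_r(\varphi)-\deg\varphi$. It lies between $0$ and $(r-1)\gamma$, and it does not change when $\varphi$ is translated.
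\end{lm}
\begin{proof}
Put $\cM:=\cO\big(\Gamma_\varphi+(r-1)(B\times\{0\})\big)$. By Abel's theorem and the seesaw principle, spectral divisors of type $(r,\varphi)$ are the divisors of those sections of bundles $\cM\otimes p_B^*\cN^\vee$ which vanish identically on no fibre. They correspond to the line subbundles $\cN\subset\cW_\varphi$, and
$$d(Z)=\deg\varphi-\deg\cN\ .$$
Since $\Gamma_\varphi^2=0$, we have $\cM^2=2(r-1)\deg\varphi$. The Riemann-Roch theorem on $B\times\hat A$ and on $B$ gives $\deg\cW_\varphi=(r-1)\deg\varphi$. Therefore
$$\deg\cW_\varphi-r\deg\cN=r\,d(Z)-\deg\varphi=\tfrac12Z^2\ .$$
Taking the minimum proves the first claim.

A general translate of $Z$ under $\hat A$ has no common component with $Z$, so $Z^2\geq0$. The upper bound is (\ref{MS}). Finally, translating $Z$ by $a\in\hat A$ preserves $d(Z)$ and replaces $\varphi$ by $\varphi+ra$. Every translate of $\varphi$ is obtained in this way.
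\end{proof}

\end{document}
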